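\documentclass[reqno]{amsart}

\usepackage{amsfonts, amssymb, amsmath}
\title{Rank-One Metric Spaces and Embeddings into $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{abstract}
We construct a compact geodesic space of Nagata dimension one that has no
bi-Lipschitz embedding into $L^1$, although no measure on any of its weak
tangents supports two independent derivations in the sense of Weaver.

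The construction is quantitative. It gives weighted graphs of treewidth at most
$k$ whose $L^1$-distortion is at least $2^{\lfloor (k-4)/10\rfloor}$. The
multicommodity flow-cut gap therefore grows at least exponentially with the
treewidth, and with the size of an excluded minor. The proof differentiates a
Lipschitz map in five directions of the plane, one direction at a time.
\end{abstract}

\maketitle

\section{Introduction}

In 1999 Cheeger \cite{Cheeger} extended Rademacher's theorem to doubling spaces
with a Poincar\'e inequality, and he used it to rule out bi-Lipschitz embeddings
into Euclidean spaces. Gong \cite{Gong} described such differentiable structures
in terms of Weaver's derivations \cite{Weaver}, and bounded the number of
independent derivations in terms of the doubling constant. This number, the
\emph{rank}, counts the directions in which Lipschitz functions can be
differentiated.

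For embeddings into $L^1$ the rank appears to matter a great deal. Cheeger and
Kleiner proved that the Heisenberg group, of rank two, does not embed into $L^1$
\cite{CK:annals}. They also proved that Laakso spaces \cite{Laakso}, of rank one,
do embed \cite{CK:inverse}, although neither space embeds into a Banach space
with the Radon-Nikod\'ym property \cite{CK:rnp}. It is natural to ask whether a
finite-dimensional space must embed into $L^1$ once it has only one direction of
differentiation at every location and scale. We show that it need not.

\subsection{Rank and Embeddability} \label{sect_intro}

We first fix the terms of this question.

\begin{defn} \label{defn_rank}
Let $Y$ be a complete metric space.

(1) Let $\mu$ be a nonzero finite Borel measure on a closed separable subset
$Y_0 \subset Y$. A \emph{derivation} is a bounded, weak-$*$ continuous linear map
$\delta : \Lip_b(Y_0) \to L^\infty(\mu)$ that obeys the Leibniz rule. We say that
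$Y$ has \emph{rank at most one} if, for every such $Y_0$ and $\mu$, any two
derivations are linearly dependent over $L^\infty(\mu)$.

(2) A \emph{weak tangent} of $Y$ is an ultralimit of pointed spaces
$(Y,\lambda_i d,y_i)$, where $\lambda_i>0$ and $y_i \in Y$ are arbitrary.

(3) An \emph{$s$-chain} is a finite sequence whose consecutive points are at
distance at most $s$. The space $Y$ has \emph{Nagata dimension} at most $n$ if
there is a constant $C$ such that, for each $s>0$, one can color $Y$ with $n+1$
colors so that all monochromatic $s$-chains have diameter at most $Cs$.

(4) The \emph{distortion} $c_1(Y)$ is the infimum of those $D$ for which some
$F : Y \to L^1$ satisfies $D^{-1}d(x,y) \leq \|F(x)-F(y)\|_1 \leq d(x,y)$ for all
$x,y \in Y$.
\end{defn}

Doubling spaces have finite Nagata dimension \cite{LS:nagata}. Some hypothesis of
this kind is needed for any embedding theorem, because of expander graphs. Under
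it, the case of rank zero is understood. If no weak tangent contains a rectifiable
set of positive length, then the space is bi-Lipschitz to a snowflake \cite{CC},
and snowflakes of finite Nagata dimension embed into Hilbert space \cite{NS},
hence into $L^1$. The theorem that covers Laakso spaces reads as follows.

\begin{thm}[Cheeger-Kleiner, 2013] \label{thm_ck}
Let $u : Y \to \R$ be Lipschitz. Suppose there is a constant $C$ such that, for
every bounded interval $J$, all $|J|$-chains in $u^{-1}(J)$ have diameter at most
$C|J|$. Then $c_1(Y) < \infty$.
\end{thm}

A second source of positive results is graph theory. Gupta, Newman, Rabinovich,
and Sinclair \cite{GNRS} conjectured that weighted graphs with a fixed excluded
minor have uniformly bounded $L^1$-distortion, and they proved this for treewidth
two. Two recent preprints announce the planar case \cite{OAI:planar} and the case
of bounded treewidth \cite{OAI:tw}. We use neither in our proofs.

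\subsection{New Results}

Our first theorem shows that the single function $u$ in Theorem \ref{thm_ck}
cannot be replaced by the assumption that the space is one-dimensional, both
metrically and infinitesimally.

\begin{thm} \label{thm_main}
There is a compact geodesic space $X$ of finite length such that:
\begin{enumerate}
\item $X$ has Nagata dimension one;
\item every weak tangent of $X$ has rank at most one;
\item $X$ admits no bi-Lipschitz embedding into $L^1$.
\end{enumerate}
\end{thm}

The space $X$ is assembled from finite graphs. Counting the treewidth of these
graphs gives the quantitative form of the result.

\begin{thm} \label{thm_tw}
For each $k \geq 4$ there is a finite weighted graph $G$ of treewidth at most $k$
whose shortest-path metric satisfies
$$
c_1(G) \;\geq\; 2^{\lfloor (k-4)/10 \rfloor}.
$$
\end{thm}

\begin{rmk}
As far as we know, the best earlier lower bound for large $k$ was of order
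$\log k$, and came from expanders on $k$ vertices \cite{LLR}. Theorem
\ref{thm_tw} shows that the bound in \cite{OAI:tw} cannot be polynomial in $k$.
It also separates treewidth from pathwidth, since graphs of pathwidth $k$ embed
into $L^1$ with distortion $O(\sqrt{k})$ \cite{AFGN}.
\end{rmk}

The worst multicommodity flow-cut gap of a graph, over all capacities and demands,
equals its worst $L^1$-distortion over all edge lengths \cite{LLR}, \cite{GNRS}.
Also, a graph of treewidth at most $h-2$ has no $K_h$ minor. This gives:

\begin{cor}
For $k \geq 4$, the worst flow-cut gap of graphs of treewidth at most $k$ is at
least $2^{\lfloor (k-4)/10\rfloor}$. For $h \geq 6$, any constant in the
conjecture of \cite{GNRS} for $K_h$-minor-free graphs is at least
$2^{\lfloor (h-6)/10\rfloor}$.
\end{cor}

\subsection{Regarding the doubling condition}

The space $X$ is not doubling, since its vertices have many incident edges of
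comparable length. Our results therefore fall short of settling the following
question, which concerns the setting of \cite{Gong}.

\begin{ques}
If every weak tangent of a doubling metric space has rank at most one, must the
space embed bi-Lipschitzly into $L^1$?
\end{ques}

\subsection{Connections to earlier methods}

Our differentiation step (Lemma \ref{lemma_onedir}) descends from the coarse
differentiation of Eskin, Fisher, and Whyte \cite{EFW}. Lee and Raghavendra
\cite{LR} applied that method to recursively substituted graphs, to obtain the
sharp lower bound $2$ for treewidth two. The idea that monotonicity along many
directions forces two points together is due to Cheeger and Kleiner
\cite{CK:monotone}, and Lee and Sidiropoulos \cite{LS:doubling} used it in doubling
spaces lying over the plane. The $L^1$-inequality that we need is an odd-cycle
version of the $K_{2,3}$ example of Okamura and Seymour \cite{OS}.

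In \cite{CK:monotone} and \cite{LS:doubling}, curves in all directions are
differentiated with respect to one measure, which is a feature of rank two. There
are two new points here. First, the directions can be handled in succession. Each
costs two extra vertices of treewidth, and no measure sees two of them. Second,
five directions suffice to halve the Lipschitz constant on a copy of an
\emph{arbitrary} graph lying over one point of the plane. The gains therefore
multiply, while the treewidths only add.

\vspace{.05in}

{\bf Plan of the Paper}.\ Section \S\ref{sect_prelim} collects facts about graphs,
$L^1$, and derivations. Section \S\ref{sect_one} treats a single direction, and
Section \S\ref{sect_five} combines five directions to prove Theorem \ref{thm_tw}.
In Section \S\ref{sect_rank} we bound the dimension and the rank of spaces with
few circles, and we deduce Theorem \ref{thm_main}.

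\section{Preliminaries} \label{sect_prelim}

A \emph{graph} $G$ is finite, simple, and connected, has at least one edge, and has
positive edge lengths $\ell(uv)$. Its vertex set $V(G)$ carries the shortest-path
metric $d$, and $c_1(G)$ refers to this metric. We write $|G|$ for the geodesic
space in which the edges are intervals. A \emph{circle} is a subset homeomorphic
to $S^1$. For a map $F$ into a metric space, $d_F(u,v)$ is the distance between
$F(u)$ and $F(v)$.

\subsection{Treewidth and gradings}

We use these standard facts about the treewidth $\tw(G)$; see
\cite[Ch.\ 12]{Diestel}.
\begin{itemize}
\item Cycles have treewidth $2$, and adding a vertex raises the treewidth by at most $1$.
\item For $k \geq 2$, the bound $\tw \leq k$ is preserved by subdividing edges and by
gluing two graphs along a common edge.
\end{itemize}

The next notion is needed only for Theorem \ref{thm_main}. Readers interested in
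Theorem \ref{thm_tw} may ignore the word ``graded'' throughout. Fix an integer
$M \geq 2$ and put $r_k := M^{-k}$ for $k \in \Z$.

\begin{defn}
A graph $G$ is \emph{($M$-)graded} if there are sets $A_k \subset V(G)$, $k \in \Z$,
with $A_k = V(G)$ for all large $k$, such that for every $k$:
\begin{enumerate}
\item[(G1)] distinct points of $A_k$ are at distance at least $r_k$;
\item[(G2)] every circle in $|G| \setminus A_k$ has diameter less than $25\,r_{k+1}$.
\end{enumerate}
\end{defn}

A single edge of length $1$ is graded, with $A_k = \emptyset$ for $k<0$ and with
both vertices in $A_k$ for $k \geq 0$. If $4r_n$ is at most the shortest edge length
of $G$, we can cut every edge into equal pieces with lengths in $[4r_n,8r_n]$. We
call the result an \emph{$n$-subdivision} of $G$.

\begin{lemma} \label{lemma_attach}
Let $G$ be graded by $\{A_k\}$. The following holds for all large $n$. Let $\tilde G$
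be an $n$-subdivision of $G$. Form $G'$ by gluing to some edges $ab$ of $\tilde G$ a
graph $L_{ab}$ that shares only this edge with the rest. Assume that
$\diam |L_{ab}| \leq 24 r_n$, and that every path from $a$ to $b$ in $L_{ab}$ has
length at least $\ell(ab)$.

Then $|G|$ lies isometrically in $|G'|$, and the sets $A_k$ with $k<n$ satisfy
{\rm (G1)} and {\rm (G2)} in $G'$.
\end{lemma}

\begin{proof}
A detour through $L_{ab}$ can be replaced by the edge $ab$. This proves the first
claim, and (G1) follows.

For (G2), let $k<n$ and let $\Gamma$ be a circle in $|G'| \setminus A_k$. If $\Gamma$
lies in one $|L_{ab}|$, then $\diam \Gamma \leq 24r_n < 25r_{k+1}$. Otherwise
$\Gamma$ meets each set $|L_{ab}| \setminus \{a,b\}$ either not at all or in one open
arc from $a$ to $b$. Replacing these arcs by the edges $ab$ gives a circle $\Gamma'$
in $|G| \setminus A_k$, and $\diam\Gamma \leq \diam \Gamma' + 48r_n$.

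There are finitely many circles in $|G|$, and none of them avoids $A_k$ when $k$ is
large. So the positive numbers $25r_{k+1} - \diam\Gamma'$ that occur are bounded
below by a positive constant depending only on the graded graph $G$. It suffices
that $48r_n$ be smaller than this constant.
\end{proof}

\subsection{Drawn graphs}

The plane will serve to keep track of directions. The graphs need not be planar.

\begin{defn}
A \emph{drawn graph} is a graph $G$ with a map $\pi : V(G) \to \R^2$ such that
$|\pi(u)-\pi(v)| \leq \ell(uv)$ for every edge. An edge is \emph{flat} if equality
holds. When an edge is subdivided, we extend $\pi$ affinely.

For a unit vector $\theta$, an ordered pair of distinct vertices $(u,v)$ is a
\emph{$\theta$-pair} if
$$
\pi(v) - \pi(u) \;=\; d(u,v)\,\theta .
$$
A \emph{copy} of a drawn graph $H$ in $G$, with \emph{ratio} $\lambda>0$, is a map
$\iota : V(H) \to V(G)$ such that $d(\iota u, \iota v) = \lambda\, d(u,v)$ and
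$\pi(\iota u) = z + \lambda \pi(u)$, for some fixed $z \in \R^2$.
\end{defn}

The map $\pi$ is $1$-Lipschitz. Hence a flat edge is a shortest path, and a shortest
path joining a $\theta$-pair consists of flat edges parallel to $\theta$. Copies send
$\theta$-pairs to $\theta$-pairs.

\subsection{An inequality in $L^1$}

This is the only property of the target that we use.

\begin{lemma} \label{lemma_odd}
For all $x,y,p_1,\ldots,p_5 \in L^1$, with $p_0 := p_5$,
$$
\|x-y\|_1 + \sum_{j=1}^5 \|p_j - p_{j-1}\|_1 \;\leq\;
\sum_{j=1}^5 \big( \|x-p_j\|_1 + \|y-p_j\|_1 \big).
$$
\end{lemma}

\begin{proof}
By integration it suffices to treat real numbers. Since
$|s-t| = \int_\R |\chi_{\{s>\tau\}} - \chi_{\{t>\tau\}}|\,d\tau$, we may assume
that all seven numbers lie in $\{0,1\}$. The claim is equivalent to
$$
2|x-y| \;\leq\; \sum_{z \in \{x,y\}} \sum_{j=1}^5
\big( |p_{j-1}-z| + |z-p_j| - |p_{j-1}-p_j| \big),
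$$
where the outer sum has one term for $x$ and one for $y$. Every summand is
nonnegative. As $5$ is odd, $p_{j-1} = p_j$ for some $j$. If $x \neq y$, then one of
$x,y$ differs from this common value, and the corresponding summand equals $2$.
\end{proof}

\subsection{Derivations and curve fragments}

A \emph{fragment} in $Y$ is a bi-Lipschitz map $\gamma$ from a compact subset of $\R$
to $Y$. An \emph{Alberti representation} of a finite measure $\nu$ consists of a
probability measure $P$ on fragments and finite measures $\nu_\gamma$, each
absolutely continuous with respect to length on the image of $\gamma$, such that
$$
\nu(S) \;=\; \int \nu_\gamma(S)\,dP(\gamma) \quad \text{for all Borel sets } S;
$$
see \cite{Bate}. We need the following consequence of the correspondence in
\cite[\S3]{Schioppa}.

\begin{thm}[Schioppa] \label{thm_schioppa}
Let $\mu$ be a nonzero finite Borel measure on a complete separable metric space $Y$
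that supports two linearly independent derivations. Then there are a compact set $K$
with $\mu(K)>0$, a $1$-Lipschitz map $f : Y \to \R^2$, and disjoint open sets
$\Omega_1,\Omega_2 \subset \R^2 \setminus \{0\}$, each invariant under multiplication
by nonzero scalars, with the following property. For $j=1,2$, the measure $\mu|_K$ has
an Alberti representation in which $P$-almost every fragment satisfies
$(f \circ \gamma)'(t) \in \Omega_j$ for a.e.\ $t$.
\end{thm}

\section{The Case of One Direction} \label{sect_one}

At the cost of two units of treewidth, any Lipschitz map can be made to stretch all
$\theta$-pairs of a given graph by nearly the same factor.

\begin{lemma} \label{lemma_onedir}
Let $H$ be a graded drawn graph, let $\theta \in \R^2$ be a unit vector, and let
$\e \in (0,1)$. There is a graded drawn graph $G$ with $\tw(G) \leq \tw(H)+2$ and
the following property. For every $1$-Lipschitz map $F$ from $V(G)$ to a metric space,
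there are a copy $\iota$ of $H$ in $G$ and a number $c \in [0,1]$ such that
$$
(c-\e)\, d(\iota u,\iota v) \;\leq\; d_F(\iota u,\iota v) \;\leq\; c\, d(\iota u,\iota v)
$$
for all $\theta$-pairs $(u,v)$ of $H$.
\end{lemma}

The proof has three parts:
\begin{enumerate}
\item we repeatedly suspend small copies of $H$ between the endpoints of flat edges;
\item we select an edge on which $F$ is almost fastest, with a penalty for deviating
from the direction $\theta$;
\item we compare this edge with detours through the copy suspended from it.
\end{enumerate}
It is essential that the copies are never rotated, so that other directions can be
treated later. The penalty makes this possible. The selection of its size in Step 2
is a familiar device from the theory of viscosity solutions \cite{CIL}.

\begin{proof}[Proof of Lemma \ref{lemma_onedir}]
After a rotation and a translation of the plane, $\theta = (1,0)$ and $\pi$ vanishes at
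some vertex of $H$. Let $\Delta := \diam|H|$, so that $|\pi| \leq \Delta$ on $V(H)$, and
let $\delta$ be the shortest edge length of $H$. Choose in turn an integer $I$, a
negative integer power $\beta$ of $M$, and a positive integer $T$ such that
\begin{equation} \label{eq_params}
I \geq \frac{6}{\e}, \qquad
\beta\Delta \leq \frac{1}{10}, \qquad
\frac{8 \cdot 2^I \beta \Delta^2}{\delta} \leq \frac{\e}{3}, \qquad
\frac{8(I+1)}{T\beta\delta} \leq \frac{\e}{3}.
\end{equation}

\vspace{.05in}
{\em Step 1:\ Construction}.\ Let $G_0$ be one flat edge of length $1$, parallel to
$\theta$. Given the graded drawn graph $G_g$, take $n$ as in Lemma \ref{lemma_attach}
and an $n$-subdivision $\tilde G_g$. Put $\lambda := \beta r_n$. For each flat edge $ab$
of $\tilde G_g$, take a new duplicate $H_{ab}$ of $H$, with lengths multiplied by
$\lambda$, and draw it by
$$
u \;\longmapsto\; \tfrac12\big(\pi(a)+\pi(b)\big) + \lambda\,\pi(u).
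$$
Join each vertex of $H_{ab}$ to both $a$ and $b$ by flat edges, which we call
\emph{spokes}. The result is $G_{g+1}$, and we put $G := G_T$.

The graph $L_{ab}$ glued along $ab$ is $H_{ab}$ with two vertices added. Hence
$\tw(G_g) \leq \tw(H)+2$ for all $g$.

The length of a spoke differs from $\ell(ab)/2$ by at most $\lambda\Delta \leq r_n/10$.
So spokes have length at least $r_n$, and $\diam|L_{ab}| \leq 24r_n$. Since $ab$ is flat,
no path from $a$ to $b$ is shorter than $\ell(ab)$. By Lemma \ref{lemma_attach}, $|G_g|$
lies isometrically in $|G_{g+1}|$. A path that leaves $H_{ab}$ and returns uses two
spokes, and is longer than $\lambda\Delta$. Thus $H_{ab}$ is a copy of $H$ in $G_{g+1}$,
and hence in $G$.

To grade $G_{g+1}$, keep the sets $A_k$ of $G_g$ for $k<n$. Write $\lambda = M^{-s}$. For
$k \geq n$, let $A_k$ consist of $V(\tilde G_g)$ and, in every $H_{ab}$, the duplicate of
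the set $A_{k-s}$ of $H$. Edges of $\tilde G_g$ and spokes have length at least
$r_n \geq r_k$, so (G1) follows from (G1) for $H$. A circle avoiding $V(\tilde G_g)$ lies
in one $|H_{ab}|$, so (G2) follows from (G2) for $H$.

\vspace{.05in}
{\em Step 2:\ Selection of an edge}.\ Let $F$ be $1$-Lipschitz on $V(G)$. Call an edge
$uv$ \emph{admissible} if it is flat and $\pi(v)-\pi(u) = \pm(t,y)$ with $t>0$. Its
\emph{slope} is $\eta := y/t$. For $K \geq 1$ define its \emph{score}
$$
\Phi_K(uv) \;:=\; \frac{d_F(u,v)}{t} - K\eta^2 \;\leq\; \sqrt{1+\eta^2} - K\eta^2 \;\leq\; 1 .
$$
Let $\sigma_g(K)$ be the largest score of an admissible edge of $G_g$. Clearly
$\sigma_0(K) \geq 0$, and $\sigma_g(K)$ is nonincreasing in $K$. When an admissible edge is
cut into equal pieces, the triangle inequality shows that some piece has at least the same
score. So $\sigma_g(K)$ is nondecreasing in $g$, and takes values in $[0,1]$.

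Applying the pigeonhole principle to $\sum_{i=0}^I \sigma_g(2^i)$, we find $g<T$ with
$$
\sigma_{g+1}(2^i) - \sigma_g(2^i) \;\leq\; \gamma := \frac{I+1}{T}
\qquad \text{for } i=0,\ldots,I.
$$
For this $g$, there is $K \in \{2,4,\ldots,2^I\}$ with
$\sigma_g(K/2) - \sigma_g(K) \leq 1/I$. Take an admissible edge of $G_g$ with score
$\Phi_K = \sigma_g(K)$, and let $\eta$ be its slope. Its score $\Phi_{K/2}$ is
$\sigma_g(K) + K\eta^2/2$, so
\begin{equation} \label{eq_slope}
K\eta^2 \;\leq\; \frac{2}{I} \;\leq\; \frac{\e}{3},
\qquad \text{and in particular } |\eta| \leq 1.
\end{equation}

Put $c := \sigma_{g+1}(K)$. Some piece $ab$ of this edge in $\tilde G_g$ has score at least
$c-\gamma$. Order its endpoints so that $\pi(b)-\pi(a) = (t,\eta t)$ with $t>0$. Then
\begin{equation} \label{eq_ab}
d_F(a,b) \;\geq\; (c-\gamma)\,t + K\eta^2 t,
\qquad 2\sqrt2\, r_n \leq t \leq 8r_n .
\end{equation}
Here $n$ and $\lambda$ are those used to build $G_{g+1}$. We claim that the copy $H_{ab}$
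and the number $c$ have the required property.

\vspace{.05in}
{\em Step 3:\ Comparison with detours}.\ Let $(u,v)$ be a $\theta$-pair in $H_{ab}$, and
put $h := d(u,v) \geq \lambda\delta$. A shortest path from $u$ to $v$ consists of admissible
edges of $G_{g+1}$ with slope $0$. Each has score at most $c$, so $d_F(u,v) \leq ch$.

For the lower bound, write $\pi(u)-\pi(a) = (t_1,y_1)$ and $\pi(b)-\pi(v) = (t_2,y_2)$. Then
$$
t_1+t_2 = t-h, \qquad y_1+y_2 = \eta t, \qquad t_i \geq t/2 - \lambda\Delta \geq r_n .
$$
Put $e_i := y_i - \eta t_i$. Then $e_1+e_2 = \eta h$. Since $u$ and $v$ are drawn within
$\lambda\Delta$ of the midpoint of $\pi(a)$ and $\pi(b)$, we have
$|e_i| \leq 2\lambda\Delta$. Therefore
$$
\sum_{i=1}^2 \frac{y_i^2}{t_i}
\;=\; \eta^2(t-h) + 2\eta^2 h + \sum_{i=1}^2 \frac{e_i^2}{t_i}
\;\leq\; \eta^2 t + \eta^2 h + \frac{8\lambda^2\Delta^2}{r_n}.
$$
The spokes $au$ and $vb$ are admissible edges of $G_{g+1}$, so their scores are at most $c$.
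This gives
$$
d_F(a,u) + d_F(v,b) \;\leq\;
c\,(t-h) + K\eta^2 t + K\eta^2 h + \frac{8K\lambda^2\Delta^2}{r_n}.
$$
Subtracting this from \eqref{eq_ab} and using the triangle inequality, we obtain
$$
d_F(u,v) \;\geq\; ch - \gamma t - K\eta^2 h - \frac{8K\lambda^2\Delta^2}{r_n}.
$$
Recall that $\lambda = \beta r_n$, $h \geq \beta r_n \delta$, $t \leq 8r_n$, and
$K \leq 2^I$. By \eqref{eq_params} and \eqref{eq_slope}, each of the last three terms is at
most $\e h/3$ in absolute value. Hence $d_F(u,v) \geq (c-\e)h$.
\end{proof}

\section{The Case of Five Directions} \label{sect_five}

Theorem \ref{thm_tw} follows by iterating the next lemma. In its proof the given graph is
drawn at a single point of the plane, so its edges belong to none of the five directions.

\begin{lemma} \label{lemma_double}
For every graded graph $Z$ there is a graded graph $G$ such that
$$
\tw(G) \;\leq\; \max\{\tw(Z),4\} + 10
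\quad \text{and} \quad
c_1(G) \;\geq\; 2\,c_1(Z).
$$
\end{lemma}

\begin{proof}
For $j \in \Z$ put $\theta_j := (\cos(j\pi/5), \sin(j\pi/5))$. Then
\begin{equation} \label{eq_theta}
\theta_{j+5} = -\theta_j, \qquad
\theta_{j-1} + 2\theta_j + \theta_{j+1} = \kappa\,\theta_j, \qquad
\kappa := 2 + 2\cos(\pi/5) \in (3.618, 4).
\end{equation}

\vspace{.05in}
{\em Step 1:\ Pentagrams}.\ Take $n$ as in Lemma \ref{lemma_attach} and an $n$-subdivision
$\tilde Z$ of $Z$. Set $\pi := 0$ on $V(\tilde Z)$. For each edge $xy$ of $\tilde Z$, put
$a := \ell(xy)/4$ and add new vertices $p_j, q_j^x, q_j^y$, for $j=1,\ldots,5$, drawn at
$$
\pi(p_j) := (-1)^j a\,(\theta_j + \theta_{j+1}), \qquad
\pi(q_j^x) = \pi(q_j^y) := (-1)^j a\,\theta_j .
$$
Put $p_0 := p_5$; by \eqref{eq_theta} this agrees with the formula for $j=0$. For
$j = 1,\ldots,5$ and $z \in \{x,y\}$, add the following flat edges:
\begin{itemize}
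\item $z q_j^z$, which has length $a$ and is parallel to $\theta_j$;
\item $q_j^z p_j$, which has length $a$ and is parallel to $\theta_{j+1}$;
\item $p_{j-1}p_j$, which by \eqref{eq_theta} has length $\kappa a$ and is parallel to $\theta_j$.
\end{itemize}
Call the resulting drawn graph $H_0$.

The graph $L_{xy}$ glued along $xy$ is a subdivision of a $5$-cycle with two vertices added.
So $\tw(H_0) \leq \max\{\tw(Z),4\}$. Every path from $x$ to $y$ in $L_{xy}$ has length at least
$4a = \ell(xy)$, and every point of $|L_{xy}|$ is within $\ell(xy) \leq 8r_n$ of $x$. Thus Lemma
\ref{lemma_attach} applies, and $Z$ lies isometrically in $H_0$. All edges of $H_0$ have length
at least $r_n$. So $H_0$ is graded, with the sets $A_k$ of $Z$ for $k<n$ and with
$A_k := V(H_0)$ for $k \geq n$.

\vspace{.05in}
{\em Step 2:\ Successive differentiation}.\ Put $\e := 1/250$. For $j=1,\ldots,5$, let $H_j$ be
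the graph that Lemma \ref{lemma_onedir} produces from $H_{j-1}$, $\theta_j$, and $\e$. Then
$G := H_5$ is graded and has the stated treewidth.

Suppose that $F_5 : V(G) \to L^1$ satisfies
\begin{equation} \label{eq_bilip}
D^{-1}d \;\leq\; d_{F_5} \;\leq\; d .
\end{equation}
For $j=5,4,\ldots,1$ in turn, apply Lemma \ref{lemma_onedir} to the map $F_j$ on $V(H_j)$. This
gives a copy $\iota_j$ of $H_{j-1}$ in $H_j$, with ratio $\lambda_j$, and a number
$c_j \in [0,1]$. Put
$$
F_{j-1} \;:=\; \lambda_j^{-1}\, F_j \circ \iota_j .
$$
Each $F_{j-1}$ again satisfies \eqref{eq_bilip}. A composition of copies is a copy, so it sends
$\theta_j$-pairs of $H_0$ to $\theta_j$-pairs of $H_{j-1}$. Hence $F := F_0$ satisfies
\begin{equation} \label{eq_speeds}
(c_j - \e)\,\ell(uv) \;\leq\; d_F(u,v) \;\leq\; c_j\, \ell(uv)
\end{equation}
for all $j = 1,\ldots,5$ and all flat edges $uv$ of $H_0$ that are parallel to $\theta_j$.

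\vspace{.05in}
{\em Step 3:\ Contraction}.\ Let $xy$ be an edge of $\tilde Z$, and put $c_6 := c_1$. By
\eqref{eq_speeds}, the vertices attached to this edge satisfy
$$
d_F(z,p_j) \leq a\,(c_j + c_{j+1}) \ \text{ for } z \in \{x,y\},
\qquad
d_F(p_{j-1},p_j) \geq \kappa a\,(c_j - \e).
$$
Lemma \ref{lemma_odd} now gives
\begin{eqnarray*}
d_F(x,y) &\leq& 4a\sum_{j=1}^5 c_j \;-\; \kappa a \sum_{j=1}^5 (c_j - \e)
\;\leq\; 5(4-\kappa)\,a + 20\,\e a \\
&\leq& (1.91 + 0.08)\,a \;<\; \tfrac12\,\ell(xy).
\end{eqnarray*}
This holds for every edge of $\tilde Z$, so $F$ is $\frac12$-Lipschitz on $V(Z)$. It still
satisfies the lower bound in \eqref{eq_bilip}. The map $2F$ therefore shows that
$c_1(Z) \leq D/2$.
\end{proof}

Starting from a single edge and applying Lemma \ref{lemma_double} $j$ times, we obtain the
following. It contains Theorem \ref{thm_tw}.

\begin{cor} \label{cor_graphs}
For all integers $M \geq 2$ and $j \geq 0$ there is an $M$-graded graph $G$ with
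$\tw(G) \leq 4+10j$ and $c_1(G) \geq 2^j$. \qed
\end{cor}

\section{Rank Bounds for Spaces with Few Circles} \label{sect_rank}

The graphs above have large treewidth. At any one scale, however, they look like trees once a
widely separated set of points is removed. We show that this forces parts (1) and (2) of
Theorem \ref{thm_main}.

\begin{defn}
Let $X$ be a geodesic space. A \emph{$(\rho,\Lambda)$-cut} is a set $A \subset X$ whose distinct
points are at distance at least $\Lambda\rho$, and which meets every circle of diameter at least
$\rho$. We say that $X$ has \emph{few circles} if, for each $\Lambda \geq 1$ and all sufficiently
small $r>0$, it has a $(\rho,\Lambda)$-cut for at least one
$\rho \in \{r,\; r/(25\Lambda)\}$.
\end{defn}

\subsection{Heights and dimension}

Let $A$ be a $(\rho,\Lambda)$-cut. For $x,y$ in the same path component $U$ of $X \setminus A$, let
$D(x,y)$ be the least number of paths in $U$, each of diameter at most $\rho$, whose concatenation
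joins $x$ to $y$. This is an integer-valued metric on $U$, and $d \leq \rho D$. Fix a point $o$ in
each component and define the \emph{height} $h(x) := D(o,x)$. The next lemma is a form of Manning's
bottleneck argument \cite{Manning}.

\begin{lemma} \label{lemma_height}
If $x$ and $y$ are joined by a path in $X \setminus A$ on which $h \geq N$, with $N \in \Z$, then
$D(x,y) \leq h(x) + h(y) - 2N + 8$.
\end{lemma}

\begin{proof}
If $N \leq 1$, use $D(x,y) \leq h(x)+h(y)$. Assume $N \geq 2$, and call the given path $\beta$. Let
$\alpha_x$ be a concatenation of $h(x)$ paths as above, from $o$ to $x$. A point $z$ on its $i$th
piece has $h(z) \leq i$ and $D(z,x) \leq h(x)-i+1$. Hence
\begin{equation} \label{eq_onpath}
D(z,x) \;\leq\; h(x) - h(z) + 1 \qquad \text{for } z \in \alpha_x .
\end{equation}
Define $\alpha_y$ in the same way.

Choose arcs $\alpha \subset \alpha_x$ and $\alpha' \subset \alpha_y \cup \beta$, both from $o$ to $x$.
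On short subarcs $h$ varies by at most $1$, so some $z \in \alpha$ has $h(z) = N-2$. If
$z \notin \alpha'$, then the component of $\alpha \setminus \alpha'$ containing $z$, together with a
subarc of $\alpha'$, forms a circle in $X \setminus A$. Its diameter is less than $\rho$. In either
case there is $w \in \alpha'$ with $D(z,w) \leq 1$.

Then $N-3 \leq h(w) \leq N-1$, so $w \notin \beta$, and therefore $w \in \alpha_y$. By
\eqref{eq_onpath} for $x$ and for $y$,
$$
D(x,y) \;\leq\; \big(h(x)-N+3\big) + 1 + \big(h(y)-N+4\big). \qedhere
$$
\end{proof}

\begin{lemma} \label{lemma_nagata}
A bounded geodesic space with few circles has Nagata dimension at most one.
\end{lemma}

\begin{proof}
By boundedness we need only consider small $s>0$. There is a $(\rho,15)$-cut $A$ with
$s \leq \rho \leq 375s$. Let $B$ be the union of the closed balls of radius $\rho$ centered in $A$.
Give $B$ the color $0$, and color each $x \notin B$ by the parity of $h(x)$.

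Consider a monochromatic $\rho$-chain outside $B$. Geodesics between its consecutive points avoid $A$,
so consecutive heights differ by at most $1$. By parity all the heights equal one number $N$, and
$h \geq N-1$ on the geodesics. By Lemma \ref{lemma_height}, the chain has diameter at most $10\rho$.

For a general monochromatic $\rho$-chain, it follows that two successive visits to $B$ are at distance
at most $12\rho$. The centers of the corresponding balls are within $14\rho$ of each other, so they
coincide. A chain that meets $B$ thus stays within $12\rho$ of one point of $A$. So all monochromatic
$s$-chains have diameter at most $24\rho \leq 9000s$.
\end{proof}

\subsection{Derivations on weak tangents}

At most of its points, a curve in a rooted tree runs in the direction of the root. We use this to attach
one approximate direction to each point, independently of the curve, in the spirit of the tangent fields
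of Alberti, Cs\"ornyei, and Preiss \cite{ACP}.

\begin{lemma} \label{lemma_rank}
If $X$ is a bounded geodesic space with few circles, then every weak tangent of $X$ has rank at most one.
\end{lemma}

\begin{proof}
Let $Y$ be the ultralimit of $(X,\lambda_i d,x_i)$. If the ultralimit of $\lambda_i$ is zero, then $Y$ is
a point, so assume otherwise. Suppose that some measure $\mu$ as in Definition \ref{defn_rank} supports two
independent derivations. Take $K$, $f$, $\Omega_1$, $\Omega_2$ from Theorem \ref{thm_schioppa}. By
restricting their domains, we may assume that all fragments take values in $K$.

\vspace{.05in}
{\em Step 1:\ Descents}.\ Fix an integer $Q \geq 6$. Since $X$ has few circles, there are arbitrarily small
$\rho>0$ such that $(X,\lambda_i d)$ has a $(\rho,Q^4)$-cut for almost every $i$, in the sense of the
ultrafilter. Fix a sequence of such numbers tending to $0$. All limits as $\rho \to 0$ are along this
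sequence.

For each such $\rho$, choose a finite $\rho/10$-net of $K$ and representatives of its points. For almost
every $i$, their mutual distances in $(X,\lambda_i d)$ are correct up to $\rho/10$. So we obtain a rescaling
$X'$ of $X$, a $(\rho,Q^4)$-cut $A$ of $X'$, and a Borel map $\psi : K \to X'$ with finite range such that
\begin{equation} \label{eq_psi}
\big| d(\psi x,\psi y) - d(x,y) \big| \;\leq\; \rho/2 \qquad \text{for all } x,y \in K.
\end{equation}

Let $h$ be the height on $X' \setminus A$. Call $y \in K$ a \emph{descent} of $x \in K$ if:
\begin{itemize}
\item $d(\psi x, A) > Q^3\rho$, and $\psi y \notin A$;
\item $h(\psi y) = h(\psi x) - Q$;
\item some path in $X' \setminus A$ joins $\psi x$ to $\psi y$ and has $h \geq h(\psi y) - 1$.
\end{itemize}
By Lemma \ref{lemma_height} and \eqref{eq_psi}, any two descents of $x$ are within $11\rho$ of each other.
Also, every descent $y$ of $x$ satisfies
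\begin{equation} \label{eq_far}
d(x,y) \;\geq\; (Q-2)\rho .
\end{equation}
Otherwise a geodesic from $\psi x$ to $\psi y$ would avoid $A$ and show that $D(\psi x,\psi y) \leq Q-1$.

The set of descents of $x$ depends only on $\psi x$. So there is a Borel map $w : K \to K$ such that $w(x)$
is a descent of $x$ whenever one exists. Put
$$
S_j \;:=\; \{ x \in K \,:\, f(w(x)) - f(x) \in \Omega_j \}, \qquad j=1,2.
$$
These Borel sets depend on $Q$ and $\rho$, and they are disjoint.

\vspace{.05in}
{\em Step 2:\ Fragments follow the descents}.\ Let $\gamma : E \to K$ be $C$-bi-Lipschitz, with
$(f\circ\gamma)' \in \Omega_j$ a.e. Writing $|\cdot|$ for Lebesgue measure, we claim that
\begin{equation} \label{eq_follow}
\lim_{Q \to \infty} \, \limsup_{\rho \to 0} \,
\big| \{ t \in E \,:\, \gamma(t) \notin S_j \} \big| \;=\; 0 .
\end{equation}
Assume $Q \geq 2C$. Put $L := Q^2\rho$ and $W_t := [t-L,t+L]$. We discard three sets of parameters.

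(a) Discard $t$ unless $(f \circ \gamma)'(t)$ exists and lies in $\Omega_j$, every subinterval of $W_t$ of
length $\rho/(4C)$ meets $E$, and
\begin{equation} \label{eq_taylor}
\big| f(\gamma(s)) - f(\gamma(t)) - (s-t)(f\circ\gamma)'(t) \big| \;\leq\; \rho
\qquad \text{for all } s \in E \cap W_t .
\end{equation}
For fixed $Q$, the discarded measure tends to $0$ with $\rho$, because almost every $t \in E$ is a point of
density and of differentiability.

(b) Discard $t$ if $d(\psi\gamma(t),A) \leq Q^3\rho$. Since $A$ is $Q^4\rho$-separated, any two such parameters
are at distance either at most $3CQ^3\rho$ or at least $Q^4\rho/(2C)$. The discarded measure is therefore at most
$(6C^2/Q)\diam E + o(1)$ as $\rho \to 0$.

Let $t$ be a remaining parameter and let $s \in E \cap W_t$. By (a), there is a monotone sequence in $E$ from $t$
to $s$ with steps at most $\rho/(2C)$. Its image under $\psi \circ \gamma$ is a $\rho$-chain. By (b), the geodesics
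between consecutive points of this chain avoid $A$. So $h$ changes by at most $1$ along each of them.

(c) Discard a remaining $t$ if $h(\psi\gamma(s)) > h(\psi\gamma(t)) - Q$ for all $s \in E \cap W_t$. Let $t,t'$ be
two such parameters with $|t-t'| \leq L$. The chain of geodesics between them has height at least
$\max\{h(\psi\gamma(t)), h(\psi\gamma(t'))\} - Q$. Lemma \ref{lemma_height} gives
$D(\psi\gamma(t),\psi\gamma(t')) \leq 2Q+8$, and so $|t-t'| \leq C(2Q+9)\rho$. The discarded measure is therefore at
most $C(2Q+9)Q^{-2}\diam E + o(1)$.

Now let $t$ survive all three steps, and put $x := \gamma(t)$. One of the chains from $t$ reaches the height
$h(\psi x)-Q$. The first parameter $s \in E \cap W_t$ at which it does so gives a descent $\gamma(s)$ of $x$. Thus
$d(\gamma(s),w(x)) \leq 11\rho$, and $|s-t| \geq (Q-2)\rho/C$ by \eqref{eq_far}. Together with \eqref{eq_taylor},
this yields
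$$
\left| \frac{f(w(x)) - f(x)}{s-t} - (f\circ\gamma)'(t) \right| \;\leq\; \frac{12\,C}{Q-2}.
$$
So $x \in S_j$, unless $(f\circ\gamma)'(t)$ is within $12C/(Q-2)$ of the complement of $\Omega_j$. Since $\Omega_j$ is
open, the set of such $t$ has measure tending to $0$ as $Q \to \infty$. This proves \eqref{eq_follow}.

\vspace{.05in}
{\em Step 3:\ Integration}.\ Let $(P,\nu_\gamma)$ be the $j$th Alberti representation of $\mu|_K$. By absolute
continuity, \eqref{eq_follow} remains true with $\nu_\gamma(K \setminus S_j)$ in place of the Lebesgue measure, for
$P$-a.e.\ $\gamma$. These quantities are dominated by the integrable function $\nu_\gamma(K)$. Applying the reverse
Fatou lemma in $\rho$ and dominated convergence in $Q$, we get
$$
\lim_{Q\to\infty} \, \limsup_{\rho \to 0} \, \mu(K \setminus S_j) \;=\; 0, \qquad j=1,2.
$$
For large $Q$ and small $\rho$, the disjoint subsets $S_1$ and $S_2$ of $K$ both have measure greater than
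$\mu(K)/2$. This is a contradiction.
\end{proof}

\subsection{The counterexample}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We first read off cuts from a grading. Let $G$ be $M$-graded, with $M \geq 625\Lambda^2$. By (G1) and (G2), the set
$A_k$ is a $(\rho,\Lambda)$-cut whenever
$$
25\,r_{k+1} \;\leq\; \rho \;\leq\; r_k/\Lambda .
$$
If $r>0$ lies in none of these intervals, then $r_k/\Lambda < r < 25r_k$ for some $k$. In that case
$\rho = r/(25\Lambda)$ lies in the interval with index $k$. So for \emph{every} $r>0$, the space $|G|$ has a
$(\rho,\Lambda)$-cut with $\rho \in \{r, r/(25\Lambda)\}$. This property is invariant under rescaling.

For $j \geq 1$, let $G_j$ be the graph of Corollary \ref{cor_graphs} with $M = 625j^2$. Rescale these graphs one after
another, so that the total length $\ell_j$ and the shortest edge length $\delta_j$ of $G_j$ satisfy
$$
\ell_j \;\leq\; 2^{-j-1}, \qquad \ell_{j+1} \;\leq\; \frac{\delta_j}{625j^2}.
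$$
Let $X$ be the interval $[0,1]$ with each $|G_j|$ attached by one vertex at the point $2^{-j}$, equipped with the path
metric. This is a compact geodesic space of finite length. It contains each $|G_j|$ isometrically, so
$c_1(X) \geq 2^j$ for all $j$. This proves (3).

It remains to check that $X$ has few circles. Fix $\Lambda \geq 1$, and let $r$ be so small that the first index $j$ with
$\delta_j < \Lambda r$ satisfies $j \geq \Lambda$. Choose a $(\rho,\Lambda)$-cut $A'$ of $|G_j|$ with
$\rho \in \{r, r/(25\Lambda)\}$, and put
$$
A \;:=\; A' \cup \bigcup_{i<j} V(G_i).
$$
For $i<j$, a vertex of $G_i$ is at distance at least $\delta_i \geq \Lambda\rho$ from the other vertices of $G_i$. It is at
distance at least $2^{-i-1} \geq \delta_i$ from all later graphs. So $A$ is $\Lambda\rho$-separated.

Every circle in $X$ lies in a single $|G_i|$. If $i<j$, it meets $V(G_i)$. If $i=j$ and its diameter is at least $\rho$, it
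meets $A'$. If $i>j$, its diameter is at most
$$
\ell_{j+1} \;<\; \frac{\Lambda r}{625\Lambda^2} \;<\; \rho .
$$
Thus $A$ is a $(\rho,\Lambda)$-cut of $X$.

Part (2) now follows from Lemma \ref{lemma_rank}. Part (1) follows from Lemma \ref{lemma_nagata}, since a space that contains
an interval does not have Nagata dimension zero.
\end{proof}

\begin{thebibliography}{GNRS04}

\bibitem[AFGN22]{AFGN}
I.~Abraham, A.~Filtser, A.~Gupta, and O.~Neiman,
\emph{Metric embedding via shortest path decompositions},
SIAM J. Comput. \textbf{51} (2022).

\bibitem[ACP10]{ACP}
G.~Alberti, M.~Cs\"ornyei, and D.~Preiss,
\emph{Differentiability of Lipschitz functions, structure of null sets, and other problems},
Proceedings of the International Congress of Mathematicians, Hyderabad, 2010.

\bibitem[Bat15]{Bate}
D.~Bate, \emph{Structure of measures in Lipschitz differentiability spaces},
J. Amer. Math. Soc. \textbf{28} (2015).

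\bibitem[CC25]{CC}
E.~Caputo and N.~Cavallucci, \emph{A characterization of snowflakes via rectifiability},
arXiv:2510.03196.

\bibitem[Che99]{Cheeger}
J.~Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces},
Geom. Funct. Anal. \textbf{9} (1999).

\bibitem[CK09]{CK:rnp}
J.~Cheeger and B.~Kleiner, \emph{Differentiability of Lipschitz maps from metric measure
spaces to Banach spaces with the Radon-Nikod\'ym property},
Geom. Funct. Anal. \textbf{19} (2009).

\bibitem[CK10a]{CK:annals}
J.~Cheeger and B.~Kleiner, \emph{Differentiating maps into $L^1$, and the geometry of BV functions},
Ann. of Math. \textbf{171} (2010).

\bibitem[CK10b]{CK:monotone}
J.~Cheeger and B.~Kleiner, \emph{Metric differentiation, monotonicity and maps to $L^1$},
Invent. Math. \textbf{182} (2010).

\bibitem[CK13]{CK:inverse}
J.~Cheeger and B.~Kleiner, \emph{Realization of metric spaces as inverse limits, and
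bilipschitz embedding in $L_1$}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[CIL92]{CIL}
M.~G. Crandall, H.~Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of
second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem[Die17]{Diestel}
R.~Diestel, \emph{Graph Theory}, 5th ed., Springer, 2017.

\bibitem[EFW12]{EFW}
A.~Eskin, D.~Fisher, and K.~Whyte, \emph{Coarse differentiation of quasi-isometries I},
Ann. of Math. \textbf{176} (2012).

\bibitem[Gon12]{Gong}
J.~Gong, \emph{Measurable differentiable structures on doubling metric spaces},
arXiv preprint, 2011, revised 2012.

\bibitem[GNRS04]{GNRS}
A.~Gupta, I.~Newman, Y.~Rabinovich, and A.~Sinclair,
\emph{Cuts, trees and $\ell_1$-embeddings of graphs}, Combinatorica \textbf{24} (2004).

\bibitem[Laa00]{Laakso}
T.~J. Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak
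Poincar\'e inequality}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[LS05]{LS:nagata}
U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and
Lipschitz extensions}, Int. Math. Res. Not. (2005).

\bibitem[LR10]{LR}
J.~R. Lee and P.~Raghavendra, \emph{Coarse differentiation and multi-flows in planar graphs},
Discrete Comput. Geom. \textbf{43} (2010).

\bibitem[LS11]{LS:doubling}
J.~R. Lee and A.~Sidiropoulos, \emph{Near-optimal distortion bounds for embedding doubling
spaces into $L_1$}, Proceedings of STOC 2011.

\bibitem[LLR95]{LLR}
N.~Linial, E.~London, and Y.~Rabinovich, \emph{The geometry of graphs and some of its
algorithmic applications}, Combinatorica \textbf{15} (1995).

\bibitem[Man05]{Manning}
J.~F. Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. \textbf{9} (2005).

\bibitem[NS11]{NS}
A.~Naor and L.~Silberman, \emph{Poincar\'e inequalities, embeddings, and wild groups},
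Compos. Math. \textbf{147} (2011).

\bibitem[OS81]{OS}
H.~Okamura and P.~D. Seymour, \emph{Multicommodity flows in planar graphs},
J. Combin. Theory Ser. B \textbf{31} (1981).

\bibitem[Ope26a]{OAI:planar}
OpenAI, \emph{Planar graph metrics embed into $L_1$ with constant distortion},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ope26b]{OAI:tw}
OpenAI, \emph{$L_1$ embeddings of graphs of bounded treewidth},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Sch16]{Schioppa}
A.~Schioppa, \emph{Derivations and Alberti representations},
Adv. Math. \textbf{293} (2016).

\bibitem[Wea00]{Weaver}
N.~Weaver, \emph{Lipschitz algebras and derivations II: exterior differentiation},
J. Funct. Anal. \textbf{178} (2000).

\end{thebibliography}

\end{document}
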